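\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\def\GL{\operatorname{GL}}
\def\Aut{\operatorname{Aut}}
\def\Ind{\operatorname{Ind}}
\def\Res{\operatorname{Res}}
\def\Eis{\operatorname{Eis}}
\def\Ad{\operatorname{Ad}}
\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\Qb{\overline{\mathbb Q}}
\def\e{\varepsilon}
\def\g{\mathfrak g}
\def\q{\mathfrak q}
\def\uu{\mathfrak u}
\def\n{\mathfrak n}
\def\sPi{{}^\sigma\Pi}
\def\bA{\overline{A}}
\def\bB{\overline{B}}

\title[Borel regulators for cusp forms on $\GL_n$]{Borel regulators for cusp forms on $\GL_n$\\ and non-critical values of adjoint $L$-functions}
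\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n$ over a number field $F$, with $n$ even or $F$ totally imaginary. Let $j\geq 2$ and assume that the weight of $\Pi$ is $2j$-regular. From the cohomology of Speh representations we construct an analogue of the group $K_{2j-1}(F)$, of rank $n[F:\Q]/2$, together with a regulator. We prove that the non-critical value $L(j,\Pi\times\Pi^\vee)$ is, Galois-equivariantly and up to an archimedean constant, the determinant of this regulator times the Betti--Whittaker periods of $\Pi$ and $\Pi^\vee$. No self-duality is assumed. For the trivial character the regulator is that of Borel.
\end{abstract}

\maketitle

\section{Introduction}

Borel's theorem expresses the values of a Dedekind zeta function at the integers $j\geq2$ as determinants of regulators. We prove an analogue for cusp forms on $\GL_n$.

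We first recall what is expected. Let $M$ be a regular pure motive of rank $n$ over a number field $F$. Throughout the paper we assume that
\begin{equation}\label{E:standing}
\text{$n$ is even or $F$ is totally imaginary,\quad and we put}\quad d=\tfrac12\,n[F:\Q].
\end{equation}
Suppose that, for each embedding of $F$, the Hodge types of $M$ are at distance at least $j$ from one another. Then the real Deligne cohomology of $(M\otimes M^\vee)(j)$ comes from the classes of type $(0,0)$ in $M\otimes M^\vee$ and has dimension $d$. So $j$ is not critical, and Beilinson's conjecture \cite{Bei} predicts that
\begin{equation}\label{E:Beilinson}
L(M\otimes M^\vee,j)\in \pi^{ndj}\cdot c(M\otimes M^\vee)\cdot\det\big({\rm reg}(\gamma_1),\dots,{\rm reg}(\gamma_d)\big)\cdot\Qb^\times .
\end{equation}
Here $c(M\otimes M^\vee)$ is a period and the $\gamma_k$ form a basis of a motivic cohomology group. For the trivial motive this group is $K_{2j-1}(F)\otimes\Q$, and (\ref{E:Beilinson}) is the theorem of Borel \cite{Bor74,Bor77}.

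Now let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n(\A)$, where $\A$ is the adele ring of $F$. Its Betti--Whittaker periods $p(\Pi,\e)$ play the role of the periods of $M$. They govern critical Rankin--Selberg values and their ratios \cite{Rag,HR,Che2}. Chen \cite{Che1} determined their behaviour under duality over $\Q$, and his restrictions on the field and the weight were removed in \cite{CCDR,JLS}. Much less is known at non-critical points. The residue of $L(s,\Pi\times\Pi^\vee)$ at $s=1$ is a product of periods of $\Pi$ and $\Pi^\vee$ in complementary degrees \cite{GHL,BR}. Prasanna and Venkatesh \cite{PV} conjecture that cuspidal cohomology contains the regulator at that point. Further to the right there are regulator formulas of rank one for some groups with Shimura varieties, for example \cite{Bei,BC,Lem}. We know of no earlier result at $j\geq2$ which applies to general cusp forms on $\GL_n$. We show that a regulator of the predicted rank $d$ is contained in the residual cohomology of $\GL_{nj}$, and that it satisfies the automorphic form of (\ref{E:Beilinson}).

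\subsection{Main results}

Let $\mu=(\mu_\tau)_{\tau:F\to\C}$ be the highest weight of the coefficient system for which $\Pi$ has cohomology. We say that $\Pi$ is \emph{$m$-regular} if
\[
\mu_{\tau,k}-\mu_{\tau,k+1}\geq m-1\quad\text{for all $\tau$ and $1\leq k<n$}.
\]
This means that the expected Hodge types are at distance at least $m$. In this case the Speh representation $J_m$ of $\GL_{nm}(\A)$ attached to $\Pi$ is cohomological. Fix a signature $\e$. The relative Lie algebra cohomology of $J_{m,\infty}$ is free of rank one, with a generator $\beta_m^\e$, over the exterior algebra
\[
A_m=H^\bullet({\rm U}(m)^d,\C)=\textstyle\bigwedge(x_{i,j}\mid 1\leq i\leq d,\ 1\leq j\leq m),\qquad \deg x_{i,j}=2j-1.
\]
Put $\bA_m=A_m/(\sum_i x_{i,1})$. In degrees below $2d(m-1)$, the classes $x\beta_m^\e$ with $x\in\bA_m$ describe exactly the Betti cohomology with the Hecke eigenvalues of $J_m$ (Corollary \ref{C:W}). In these degrees $\bA_m$ therefore acquires a structure over the rationality field $\Q(\Pi)$. We extend this structure to all degrees and scale it so that $1$ is rational. The $x_{i,j}$ are in general not cohomology classes on the locally symmetric space, so there is no formal relation between this structure and the multiplication of $\bA_m$. Our first result provides one.

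\begin{thm}[Theorem \ref{T:main 1}]\label{T:Main 1}
Assume $\Pi$ is $2m$-regular. For $1\leq j\leq m$, the span $\mathfrak X_j$ of $x_{1,j},\dots,x_{d,j}$ in $\bA_m$ is defined over $\Q(\Pi)$, and its $\Q(\Pi)$-structure is independent of $m$. The product of the elements of a rational basis of $\mathfrak X_m$ is rational.
\end{thm}

We define $K_{2j-1}(\Pi,\e)$ to be the dual of the $\Q(\Pi)$-structure of $\mathfrak X_j$. For $j\geq2$ it has a basis $\gamma_1,\dots,\gamma_d$, and we put
\[
R_j(\Pi,\e)=\det\big(\gamma_k(x_{i,j})\big)_{1\leq i,k\leq d}\in\C^\times/\Q(\Pi)^\times .
\]
When $d\geq2$, the entries are integrals of the residual differential forms $x_{i,j}\beta_j^\e$ over cycles, divided by an integral of $\beta_j^\e$. The number $R_1(\Pi,\e)$ is a similar determinant of size $d-1$. Our main theorem is the following.

\begin{thm}[Theorem \ref{T:main 2}]\label{T:Main 2}
Let $j\geq2$ and assume $\Pi$ is $2j$-regular. For all $\sigma\in\Aut(\C)$ we have
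\[
\sigma\left(\frac{L(j,\Pi\times\Pi^\vee)}{C_j(\Pi_\infty,\e)\, p(\Pi,\e)\,p(\Pi^\vee,-\e)\,R_j(\Pi,\e)}\right)
=\frac{L(j,\sPi\times\sPi^\vee)}{C_j(\sPi_\infty,\e)\, p(\sPi,\e)\,p(\sPi^\vee,-\e)\,R_j(\sPi,\e)},
\]
where $C_j(\Pi_\infty,\e)\in\C^\times$ depends only on $F$, $j$, $\e$ and $\Pi_\infty$. Moreover,
\begin{equation}\label{E:ratio}
\frac{L(j,\Pi\times\Pi^\vee)}{\Res_{s=1}L(s,\Pi\times\Pi^\vee)}\in\pi^{nd(j-1)}\cdot\frac{R_j(\Pi,\e)}{R_1(\Pi,\e)}\cdot\Qb^\times .
\end{equation}
\end{thm}

The field $F$ need not be totally real or CM, and $\Pi$ need not be self-dual in any sense. In the simplest case of higher rank the theorem reads as follows.

\begin{corollary}[Corollary \ref{C:Hilbert}]
Let $F$ be totally real of degree $d$, and let $j\geq2$ be even. Let $\Pi$ be attached to a Hilbert newform whose weights have the same parity and are at least $2j+1$. Then
\[
L(j,\Pi,\Ad)\in\pi^{d(j-2)}\cdot R_j(\Pi,\e)\cdot L(1,\Pi,\Ad)\cdot\Qb^\times .
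\]
\end{corollary}

\begin{rmk}
We compare $K_{2j-1}(\Pi,\e)$ with the $K$-theory of $F$ in \S\,\ref{S:Borel}. For $n=1$ the two agree, together with their regulators. We do not prove in general that $K_{2j-1}(\Pi,\e)$ is a motivic cohomology group; for most $\Pi$ no motive is known to exist. The case of odd $n$ over a field with a real place is not treated.
\end{rmk}

The idea of the proof is that residues of Eisenstein series define products from the cohomology of $J_a$ and $J_b$ to that of $J_{a+b}$. We show that these products are rational. We also show that each is the Pontryagin product on the homology of unitary groups, multiplied by a ratio of $L$-values. Theorem \ref{T:Main 1} comes from the case $(a,b)=(m,m)$, and Theorem \ref{T:Main 2} from the case $(a,b)=(1,j-1)$.

The main external input is Franke's work \cite{Fra98}. That a residue can be the coboundary of an Eisenstein series is an idea going back to Harder; see \cite{Fra08} for the trivial representation and \cite{Mun} for a recent treatment. Residual classes of low degree were studied by Rohlfs--Speh \cite{RoS} and Grobner \cite{Gro13,Gro14}, and Proposition \ref{P:arch}(3) and the last part of Corollary \ref{C:W} are results of their kind. The truncation in \S\,\ref{SS:trunc} is modelled on Aubert's complex \cite{Aub}, and it replaces the weighted cohomology of \cite{GHM}. For trivial coefficients, Hopf algebras built from the cohomology of all the groups $\GL_m(\Z)$ appear in \cite{BCGP}.

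In \S\,\ref{S:Speh} we recall the Speh representations and carry out the archimedean computation. In \S\,\ref{S:rational} we construct the rational structures and the products. The main results are proved in \S\,\ref{S:proof}, and \S\,\ref{S:Borel} contains the comparison with Borel's theorem.

\subsection{Notations}

Let $\g_N=\bigoplus_\tau\mathfrak{gl}_N(\C)$ be the complexified Lie algebra of $\GL_N(F\otimes\R)$, and $K_N$ the standard maximal compact subgroup. A signature $\e$ is a character of $\pi_0((F\otimes\R)^\times)$, which we compose with $\det$. Its product with the sign of the norm is denoted by $-\e$. By (\ref{E:standing}) we always have $(-1)^n\e=\e$.

Put $\mathcal S_N=\GL_N(F)\backslash\GL_N(\A)/K_N^\circ$. For an algebraic representation $V$ of $\prod_\tau\GL_N(\C)$, let $R\Gamma(\mathcal S_N,V)$ be the direct limit over all levels of the cochain complexes. It is a complex of smooth $\GL_N(\A_f)$-modules, and $[\e]$ denotes an eigenspace of $\pi_0(K_N)$. Each $\sigma\in\Aut(\C)$ gives an equivariant $\sigma$-linear isomorphism onto $R\Gamma(\mathcal S_N,{}^\sigma V)$. Isomorphisms between algebraic representations, such as those in Kostant's theorem, are chosen over the field of definition of the weight and transported by $\Aut(\C)$. For a $(\g_N,K_N)$-module $Y$ we write
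\[
H^\bullet(Y;V,\e)=H^\bullet(\g_N,K_N;Y\otimes V\otimes\e).
\]

We put $h=\log|\det|$ and $Y(k)=Y\otimes|\det|^k$. Twisting by an integer $k$ replaces $(V,\e)$ by $(V\otimes{\rm N}(\det)^{-k},(-1)^k\e)$. The resulting identification of cohomology groups commutes with $\Aut(\C)$, and we use it without comment. The symbols $\Ind$ and $Y_1\times\cdots\times Y_k$ denote \emph{unnormalized} induction from upper triangular parabolic subgroups.

We write $L(s)=L(s,\Pi\times\Pi^\vee)$ for the product over all finite places, and $L^*(1)$ for its residue at $s=1$. For non-zero quantities depending on $\Pi$, the notation $z\sim z'$ means that $\sigma\big(z(\Pi)/z'(\Pi)\big)=z(\sPi)/z'(\sPi)$ for all $\sigma$. A sign $\pm$ in a formula depends only on the ranks and degrees involved, so it is the same for all conjugates of $\Pi$.

\section{Speh representations}\label{S:Speh}

\subsection{Betti--Whittaker periods}

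Let $V_1$ have highest weight $\mu$. By Clozel \cite{Clo}, $\Pi_\infty$ is essentially tempered, $\Q(\Pi)$ is a number field, and $\sPi_f$ is the finite part of a cuspidal representation $\sPi$ with coefficients ${}^\sigma V_1$. In particular $m$-regularity is preserved by $\Aut(\C)$.

We identify $\Pi$ with $\Pi_\infty\otimes\Pi_f$ through Whittaker models. Let $t_\sigma:\Pi_f\to\sPi_f$ be the usual $\sigma$-linear isomorphism of Whittaker models \cite{RS}. The group $H^\bullet(\Pi_\infty;V_1,\e)$ is a line in its lowest degree $\nu_1$. We fix a generator $\beta_1^\e$ for each $\Pi_\infty$ and $\e$. The Betti--Whittaker periods are defined by
\[
\sigma\left(\frac{\beta_1^\e\otimes\varphi}{p(\Pi,\e)}\right)=\frac{\beta_1^\e\otimes t_\sigma\varphi}{p(\sPi,\e)},\qquad\varphi\in\Pi_f .
\]

\subsection{Residues of Eisenstein series}

Put
\[
I_m^-=\Pi\times\Pi(1-n)\times\cdots\times\Pi\big((m-1)(1-n)\big).
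\]
Up to a common twist, this is the normalized induction of $\Pi(1)\otimes\cdots\otimes\Pi(m)$. We label its factors by $1,\dots,m$ accordingly. By M{\oe}glin--Waldspurger \cite{MW} there is exactly one essentially square-integrable automorphic representation $J_m$ with this cuspidal support. The constant term identifies it with the unique irreducible submodule of $I_m^-$. This fixes a factorization $J_m=J_{m,\infty}\otimes J_{m,f}$. Applying $t_\sigma$ to the values of sections defines $t_\sigma$ on $J_{m,f}$ and on representations induced from such modules.

For a composition $c=(m_1,\dots,m_k)$ of $m$, let $P_c$ be the parabolic subgroup of type $(nm_1,\dots,nm_k)$, with unipotent radical $N_c$. Put
\[
I_c=J_{m_1}(s_1)\times\cdots\times J_{m_k}(s_k),\qquad s_i=\sum_{i'>i}m_{i'}-n\sum_{i'<i}m_{i'} .
\]
Thus $\{1,\dots,m\}$ is cut into intervals, and the highest interval is placed in the first block. At every place $v$, the module $I_{c,v}$ is a quotient of the standard module with Langlands quotient $J_{m,v}$. Hence ${\rm Hom}(I_{c,v},J_{m,v})$ is a line.

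Let $h_i$ be $\log|\det|$ of the $i$-th block, extended to $\GL_{nm}(\A)$ by the Iwasawa decomposition. Let $a+b=m$ and $f\in I_{a,b}$, and let $\Eis(f,s)$ be the Eisenstein series of the section $e^{sh_1}f$. By \cite{MW} it has at most a simple pole at $s=0$, and the residue is a surjection $\Res:I_{a,b}\to J_m$.

\begin{lemma}\label{L:residue}
We have $\Res=r_{a,b}(\Pi)\cdot M_\infty\otimes M_f$, where:
\begin{itemize}
\item[(1)] $r_{a,b}(\Pi)\in\C^\times$, and $r_{1,m-1}(\Pi)=L^*(1)/L(m)$;
\item[(2)] $M_f$ commutes with the maps $t_\sigma$;
\item[(3)] $M_\infty$ depends only on $F$ and $\Pi_\infty$, and $\pi^{-ndab}M_\infty$ preserves the $\Qb$-structures induced by a $\Qb$-structure on $\Pi_\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Under the embedding of $J_m$ in $I_m^-$, the map $\Res$ is the residue of the intertwining operator $M(s)=\bigotimes_vM_v(s)$ which exchanges the two blocks. At finite places we give the integral points volume one, and we put the resulting power of the discriminant into $M_\infty(s)$. Each $M_v(s)$ is a composite of operators exchanging labels $i>b\geq i'$. These converge at $s=0$, since $i-i'\geq1$ and $\Pi_v$ is generic and essentially unitary. By the Gindikin--Karpelevich formula, $M_v(s)$ acts on spherical vectors by the local factor $r_v(s)$ of
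\[
r(s)=\prod_{i>b\geq i'}\frac{L(s+i-i')}{L(s+i-i'+1)} .
\]
We put $r_{a,b}(\Pi)=\Res_{s=0}r(s)$, $M_f=\bigotimes_{v<\infty}r_v(0)^{-1}M_v(0)$ and $M_\infty=M_\infty(0)$. For $a=1$ the product telescopes. This proves (1).

For finite $v$, the matrix coefficients of $M_v(s)$ are rational functions of $q_v^{-s}$ \cite[\S\,IV.1]{Wal}. The coefficients of their expansions are finite sums of values of the section, with rational weights. So the formation of $M_v(s)$ commutes with $t_\sigma$. The formation of $r_v(s)$ commutes with $\sigma$ by \cite[\S\,4.3]{GHL}. Evaluation at $s=0$ gives (2).

For (3), embed $\Pi_v$ in a principal series over $\Qb$, for each $v\mid\infty$. Then $M_v(s)$ is a composite of $n^2ab$ operators of rank one. Each of them is $L(s,\chi)/L(s+1,\chi)$, for some character $\chi$, times an operator with matrix coefficients in $\Qb(s)$. If $v$ is complex, this ratio lies in $\pi\cdot\Q(s)$. If $v$ is real, then $\Pi_v$ is induced from discrete series of $\GL_2(\R)$, so the characters $\chi$ come in pairs with quotient $x^p\,{\rm sgn}(x)$, $p\in\Z$. The product of the two ratios in a pair lies in $\pi\cdot\Q(s)$. The total power of $\pi$ is $n^2ab[F:\Q]/2=ndab$.
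\end{proof}

\subsection{Archimedean cohomology}

From now on $\Pi$ is $m$-regular. Let $V_m$ be the representation whose highest weight at $\tau$ has the entries $\mu_{\tau,k}+(k-1)(m-1)$ for $1\leq k\leq n$, each repeated $m$ times. This weight is dominant by regularity.

Let $\mathfrak l_m$ be the complexified Lie algebra of the real group $L_m=\GL_m(\C)^d$, and let $U_m={\rm U}(m)^d$. Then $A_m=H^\bullet(\mathfrak l_m,U_m;\C)$. We normalize $x_{i,j}$ to be the class of the form
\begin{equation}\label{E:Borel form}
(Y_1,\dots,Y_{2j-1})\longmapsto\sum_{w\in S_{2j-1}}{\rm sgn}(w)\,{\rm tr}\big(Y_{w(1)}\cdots Y_{w(2j-1)}\big)
\end{equation}
on the Hermitian matrices of the $i$-th factor. Let $\int:A_m\to\C$ be the coefficient of the top monomial. For $a+b=m$, restriction to $L_a\times L_b$ is the algebra map
\[
\Delta:A_m\to A_a\otimes A_b,\qquad x_{i,j}\longmapsto x_{i,j}\otimes1+1\otimes x_{i,j},
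\]
where $x_{i,j}=0$ in $A_a$ for $j>a$.

Write $(F\otimes\R)^n$ as an orthogonal sum of $d$ copies of $\C$, using coordinate planes at the real places and coordinate lines at the complex places. Then $(F\otimes\R)^{nm}=(\C^d)^m$. This embeds $L_m$ in $\GL_{nm}(F\otimes\R)$ as the centralizer of the diagonal torus ${\rm U}(1)^d$.

\begin{prop}\label{P:arch}
Put $\nu_m=m\nu_1+d(n-1)m(m-1)/2$.
\begin{itemize}
\item[(1)] $H^\bullet(J_{m,\infty};V_m,\e)$ is a free $A_m$-module on one generator of degree $\nu_m$. The algebra $H^\bullet(\g_{nm},K_{nm};\C)$ acts through restriction to $L_m$. In particular $dh$ acts by $\xi=2\sum_ix_{i,1}$.
\item[(2)] Shapiro's lemma and Kostant's theorem identify $H^\bullet(I_{c,\infty};V_m,\e)$ with a shift of $\bigotimes_iH^\bullet(J_{m_i,\infty};V_{m_i},(-1)^{s_i}\e)$. Its lowest degree is $\nu_m+d(m^2-\sum_im_i^2)$.
\item[(3)] There is a unique generator $\beta_m^\e$ whose image in $H^{\nu_m}(I_{m,\infty}^-;V_m,\e)$ corresponds to $\beta_1^\e\otimes\beta_1^{-\e}\otimes\cdots\otimes\beta_1^{(-1)^{m-1}\e}$.
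\item[(4)] In terms of these generators, the map $M_*:A_a\otimes A_b\to A_m$ induced by $M_\infty$ satisfies
\[
\int x\cdot M_*(y)=\pm\kappa\int\Delta(x)\cdot y
\]
for homogeneous $x$ and $y$, with a constant $\kappa=\kappa_{a,b}(\Pi_\infty,\e)\in\pi^{ndab}\cdot\Qb^\times$.
\end{itemize}
\end{prop}

\begin{proof}
Write $\g=\g_{nm}$, $K=K_{nm}$ and $V=V_m$. For a subpair $(\mathfrak h,U)$ of $(\g,K)$, let $\mathcal R_{\mathfrak h,U}$ be the derived functor of the right adjoint of restriction. We use three standard facts \cite{KV}. These functors are transitive. For a real parabolic subgroup they give parabolic induction, in degree zero. They satisfy Shapiro's lemma
\[
H^\bullet(\g,K;\mathcal R_{\mathfrak h,U}(Z)\otimes V\otimes\e)=H^\bullet(\mathfrak h,U;Z\otimes V\otimes\e).
\]
We omit $\e$ when $U$ is connected.

(1) A generic element of the Lie algebra of ${\rm U}(1)^d$ defines a $\theta$-stable parabolic subalgebra $\q_m=\mathfrak l_m\oplus\uu_m$. We use the same element for all $m$. On each factor of $\g$ it has $n$ blocks of size $m$. The space $W=V/\uu_mV$ is a line. Put $\chi_m=W^{-1}\otimes\det\uu_m$ and $S_m=\dim(\uu_m\cap\mathfrak k)$, where $\mathfrak k$ is the complexified Lie algebra of $K$. By \cite{Spe,VZ}, $J_{m,\infty}$ is the corresponding module $A_\q(\lambda)$, that is,
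\[
\mathcal R_{\q_m,U_m}(\chi_m)=J_{m,\infty}[-S_m].
\]
By Kostant's theorem, the trivial $\mathfrak l_m$-module occurs exactly once in $\chi_m\otimes H^\bullet(\uu_m,V)$, in the top degree. The other constituents have no $(\mathfrak l_m,U_m)$-cohomology. Hence $H^\bullet(\q_m,U_m;\chi_m\otimes V)$ is free of rank one over $H^\bullet(\q_m,U_m;\C)=A_m$. A count of dimensions gives $\dim\uu_m-S_m=\nu_m$ and
\begin{equation}\label{E:S}
S_{a+b}-S_a-S_b=dab(n-1).
\end{equation}

(2) Add $(-1,-2,\dots,-nm)$ to the highest weight of $V$ at $\tau$. The result consists of the numbers $\mu_{\tau,k}-k-i+1$, and those with a given $i$ form the infinitesimal character of the factor labelled $i$. Let $\n$ be the complexified Lie algebra of $N_{a,b}$. For $T\subset\{1,\dots,m\}$ of size $a$, consider the summand of $H^\bullet(\n,V)$ whose first block carries the labels in $T$. By Kostant's theorem it has degree
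\begin{equation}\label{E:length}
\ell(T)=dab(n-1)+2d\cdot\#\{(i,i')\mid i\in T,\ i'\notin T,\ i>i'\}.
\end{equation}
Only the summand with the matching infinitesimal character contributes to the cohomology of an induced module. For $I_{a,b}$ it is given by $T=\{b+1,\dots,m\}$, and $\nu_a+\nu_b+\ell(T)=\nu_m+2dab$. Iterating gives (2). The same computation with $T=\{1,\dots,a\}$ shows that the cohomology of $I_{m,\infty}^-$ has lowest degree $\nu_m$. In that degree it is spanned by the tensor in (3).

(4) We first prove the formula with some $\kappa\neq0$, for any choice of generators. Put $\mathfrak l'=\mathfrak l_a\oplus\mathfrak l_b$ and $U=U_a\times U_b$. Consider the two parabolic subalgebras $\q'=\mathfrak l'\oplus\uu'$ and $\q''=\mathfrak l'\oplus\uu''$, where
\[
\uu'=(\n\cap\mathfrak l_m)\oplus\uu_m,\qquad\uu''=\uu_a\oplus\uu_b\oplus\n .
\]
Let $\mathfrak v=\uu'\cap\uu''$ and $\mathfrak s=\mathfrak l'\oplus\mathfrak v$. Define characters of $\mathfrak l'$ by
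\[
\chi'=W^{-1}\otimes\det\uu',\qquad\chi''=W^{-1}\otimes\det\mathfrak v .
\]
On a factor of $\g$, write the space of the $k$-th block of $\mathfrak l_m$ as $\C^a_k\oplus\C^b_k$. Then $\n\cap\uu'=\bigoplus_{k\leq l}{\rm Hom}(\C^b_l,\C^a_k)$. Taking determinants shows that $\chi''=\chi_a(b)\boxtimes\chi_b(-na)$. Also $\mathfrak s$ has codimension $e=dab(n-1)$ in $\q'$. By transitivity, $\mathcal R_{\q'',U}(\chi'')=I_{a,b,\infty}[-S_a-S_b]$. We define morphisms
\begin{equation}\label{E:chain}
\mathcal R_{\q'',U}(\chi'')\longrightarrow\mathcal R_{\mathfrak s,U}(\chi'')\longrightarrow\mathcal R_{\q',U}(\chi')[e]\longrightarrow\mathcal R_{\q_m,U_m}(\chi_m)[e].
\end{equation}
The first is restriction. For the second, take the Koszul resolution of $\chi'$ by the modules coinduced from $\mathfrak s$ to $\q'$ of $\chi'\otimes\bigwedge^i(\q'/\mathfrak s)^*$, for $0\leq i\leq e$. Its last term is coinduced from $\chi''$, and we use the inclusion of that term. For the third, the induction of $\chi'$ from $(\q',U)$ to $(\q_m,U_m)$ is $\chi_m$ tensored with the densities on $U_m/U$, and we integrate the densities. By (\ref{E:S}), the composite is a homomorphism of modules $M':I_{a,b,\infty}\to J_{m,\infty}$.

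Now tensor with $V$ and take cohomology. The first two maps are linear over $H^\bullet(\mathfrak l',U;\C)=A_a\otimes A_b$, which acts by inflation. The third is linear over $A_m$, which acts on its source through $\Delta$. Therefore
\begin{equation}\label{E:linear}
M'_*(\Delta(x)y)=\pm\,x\,M'_*(y).
\end{equation}
We check that the top class survives each map. Regard $W$ as an extremal weight line of $V$. Kostant's cocycle for the summand $\chi''^{-1}$ of $H^\bullet(\uu'',V)$ spans $\det(\mathfrak v)^*\otimes W$. Its restriction to $\mathfrak v$ spans the $\chi''^{-1}$-part of $H^{\rm top}(\mathfrak v,V)=\det(\mathfrak v)^*\otimes V/\mathfrak vV$, which is a line. So the first map sends the top class to a generator of $H^{\rm top}(\mathfrak s,U;\chi''\otimes V)$. The second map is surjective in the top degree, because the earlier terms of the resolution contribute only to smaller degrees. The third is surjective in the top degree, because top cohomology is right exact. Thus $\int M'_*(y)=\kappa'\int y$ with $\kappa'\neq0$. With (\ref{E:linear}) this gives the formula for $M'$. It holds for $M_\infty$ because ${\rm Hom}(I_{a,b,\infty},J_{m,\infty})$ is a line.

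(3) By induction on $m$, what we have just proved shows that $I_{(1,\dots,1),\infty}\to J_{m,\infty}$ is surjective on top-degree cohomology. Apply this to $\Pi^\vee$. Up to a twist, the dual map is the inclusion $J_{m,\infty}\to I_{m,\infty}^-$ for $\Pi$. By Poincar\'e duality for relative Lie algebra cohomology \cite[Ch.~I]{BW}, this inclusion is injective in degree $\nu_m$.

It remains to locate $\kappa$. The generators in (3) on the two sides of $M_*$ involve the same factors $\beta_1^{\pm\e}$. So $\kappa$ does not change when we rescale these factors, and we may take them to be defined over $\Qb$. All the identifications above are defined over $\Qb$. Hence Lemma \ref{L:residue}(3) gives $\kappa\in\pi^{ndab}\cdot\Qb^\times$.
\end{proof}

\section{Rational structures on residual cohomology}\label{S:rational}

Not all of $\bA_m\beta_m^\e$ survives in Betti cohomology. We first modify Betti cohomology, in a way defined over $\Q(\Pi)$, so that it does. The main result of the section is Proposition \ref{P:product}.

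\subsection{Truncation at a finite place}\label{SS:trunc}

Let $\mathcal A$ be the space of all automorphic forms on $\GL_{nm}(\A)$. We impose no condition on the centre, so $\mathcal A$ is stable under multiplication by $h$. We use the following results.
\begin{itemize}
\item[(F1)] The relative Lie algebra complex of $\mathcal A\otimes V_m\otimes\e$ is equivariantly quasi-isomorphic to $R\Gamma(\mathcal S_{nm},V_m)[\e]$ through the de Rham complex \cite[Theorem 18]{Fra98}.
\item[(F2)] $\mathcal A$ is a direct sum over cuspidal supports \cite{FS}, and these are separated by the unramified Hecke operators \cite{JS}. Let $\mathcal A_m$ be the summand containing $J_m$. A subscript $\Pi$ denotes the corresponding generalized eigenspace.
\item[(F3)] $\mathcal A_m$ has a finite filtration which begins with $J_m[h]$ and has one graded piece $I_c[h_1,\dots,h_k]$ for each composition $c$ of $m$.
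\end{itemize}
Statement (F3) is \cite[Theorem 14]{Fra98}. Indeed, by \cite{MW} the discrete data with this cuspidal support correspond to the partitions of $\{1,\dots,m\}$ into intervals. The centres of the intervals are distinct, so each partition has exactly one dominant ordering. Franke works modulo the split centre; adjoining the polynomials in $h$ gives the form stated here.

Adjoining $h_i$ has the effect of dividing the cohomology by the class $dh_i$. So Proposition \ref{P:arch} gives, up to a shift,
\begin{equation}\label{E:graded}
H^\bullet(I_c[h_1,\dots,h_k];V_m,\e)=\bA_{m_1}\otimes\cdots\otimes\bA_{m_k}\otimes I_{c,f},
\end{equation}
and every class is represented by a cocycle with values in $I_c$.

Fix a finite place $w$ at which $\Pi$ is unramified, and a uniformizer $\varpi$. The centre of the Levi subgroup of $P_c(F_w)$ contains $(\varpi^\Z)^k$. The inducing representation of $I_{c,w}$ defines a maximal ideal $\mathfrak m_c$ of the group algebra of this lattice. For a smooth representation $Y$ of $\GL_{nm}(F_w)$, we localize its Jacquet module and put
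\[
T_c(Y)=\Ind_{P_c(F_w)}^{\GL_{nm}(F_w)}\big((Y_{N_c})_{\mathfrak m_c}\big).
\]
This functor is exact. There are compatible natural maps $Y\to T_c(Y)\to T_{c'}(Y)$ when $c'$ refines $c$. Alternating sums of them define a complex
\[
\Phi_c(Y)=\bigoplus_{c'\text{ refines }c}T_{c'}(Y),
\]
in which a composition with $k$ parts has degree $k-1$. We put $\Phi=\Phi_{(m)}$. Each $\Phi_c$ is a subcomplex of $\Phi$. Since the twists $s_i$ are integers, $\sigma$ carries these functors for $\Pi$ to those for $\sPi$.

\begin{lemma}\label{L:trunc}
The map $I_{c'}\to T_c(I_{c'})$ is an isomorphism if $c'$ refines $c$, and $T_c(I_{c'})=0$ otherwise. Hence $\Phi_c(I_{c'})$ is acyclic for $c'\neq c$, and $\Phi_c(I_c)$ is $I_c$ in a single degree. The same holds after adjoining polynomials in the $h_i$.
\end{lemma}

\begin{proof}
In normalized terms, $\Pi_w$ is induced from unramified characters $\eta_1,\dots,\eta_n$. After a common twist their real exponents lie in $(-\frac12,\frac12)$ \cite{JS}. The exponents of $I_{c',w}$ along the Borel subgroup are orderings of the characters $\eta_l|\ |^i$, where $1\leq l\leq n$ and $1\leq i\leq m$. The unramified representation $J_{m,w}$ is a subquotient of a twist of the representation induced from the characters $\eta_l\circ\det$ of $\GL_m(F_w)$. By the geometric lemma \cite{BZ}, every exponent of $I_{c',w}$ is therefore a shuffle of strings
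\[
\eta_l|\ |^{i},\ \eta_l|\ |^{i+1},\ \dots,\ \eta_l|\ |^{i'},
\]
one for each $l$ and each interval $[i,i']$ of $c'$.

A character with a larger label has a strictly larger real exponent. Comparing absolute values of central characters, we see that an exponent survives localization at $\mathfrak m_c$ if and only if each block of $c$ contains exactly the characters whose labels lie in its own interval. Suppose $c'$ does not refine $c$. Then this condition would put a higher member of some string before a lower one, which is impossible. Suppose $c'$ refines $c$. Then the surviving exponents are exactly those of the closed orbit in the geometric lemma. This proves the first statement.

So $\Phi_c(I_{c'})$ is $I_{c'}$ tensored with the cochain complex of the Boolean lattice of compositions between $c$ and $c'$. That complex is acyclic unless $c=c'$. The modules with polynomial coefficients are unions of iterated extensions of $I_{c'}$, so the last statement follows by exactness.
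\end{proof}

We put
\[
W_m^\e=H^\bullet\big(\Phi\,R\Gamma(\mathcal S_{nm},V_m)\big)[\e]_\Pi .
\]
This space is defined over $\Q(\Pi)$, and $\sigma$ maps it to the corresponding space for $\sPi$.

\begin{corollary}\label{C:W}
We have $W_m^\e=\bA_m\beta_m^\e\otimes J_{m,f}$. The map $W_m^\e\to H^\bullet(\mathcal S_{nm},V_m)[\e]_\Pi$ which sends a differential form to its class commutes with $\Aut(\C)$. It is bijective in degrees less than $\nu_m+2d(m-1)$, and in all degrees if $m=1$.
\end{corollary}

\begin{proof}
By (F3) and Lemma \ref{L:trunc}, the map $J_m[h]\to\Phi(\mathcal A_m)$ is a quasi-isomorphism. With (F1), (F2) and (\ref{E:graded}) this gives the first statement. The map to Betti cohomology is induced by the projection $\Phi\to T_{(m)}$, so it commutes with $\Aut(\C)$. The last statement follows from (F3) and Proposition \ref{P:arch}(2), because $m^2-\sum m_i^2\geq2(m-1)$ for $c\neq(m)$.
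\end{proof}

By Schur's lemma there are graded $\sigma$-linear bijections $\sigma_m^\e:\bA_m\to\bA_m$ such that
\[
\sigma(x\beta_m^\e\otimes\varphi)=\sigma_m^\e(x)\,\beta_m^\e\otimes t_\sigma\varphi .
\]
We call a family of elements $x(\sPi)\in\bA_m$ \emph{equivariant} if $\sigma_m^\e(x(\Pi))=x(\sPi)$ for all $\sigma$.

\subsection{Galois equivariance of the residue product}

For $a+b=m$ we have, up to a shift,
\begin{equation}\label{E:source}
\Ind_{P_{a,b}(\A_f)}^{\GL_{nm}(\A_f)}\Big(W_a^{(-1)^b\e}(b)\otimes W_b^\e(-na)\Big)=\bA_a\otimes\bA_b\otimes I_{a,b,f}.
\end{equation}
On this space $\sigma$ acts by $\sigma_a^{(-1)^b\e}\otimes\sigma_b^\e\otimes t_\sigma$.

\begin{prop}\label{P:product}
The map $\delta:\bA_a\otimes\bA_b\otimes I_{a,b,f}\to W_m^\e$ given by
\[
\delta(y\otimes f)=r_{a,b}(\Pi)\cdot M_*\big((\xi\otimes1)y\big)\beta_m^\e\otimes M_f(f)
\]
commutes with $\Aut(\C)$.
\end{prop}

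\begin{proof}
We first realize $\delta$ as a connecting homomorphism. Let $\mathcal E\subset\mathcal A_m$ be the $\C[h]$-span of all Laurent coefficients at $s=0$ of the series $\Eis(f,s)$, for $f\in I_{a,b}$. Take the constant term along $P=P_{a,b}$, and keep the component in which the first block has the labels $b+1,\dots,m$. This kills the residues and sends the coefficient of $s^k$ to $h_1^kf/k!$ for $k\geq0$. So we obtain an exact sequence
\begin{equation}\label{E:ext}
0\longrightarrow J_m[h]\longrightarrow\mathcal E\longrightarrow I_{a,b}[h_1,h_2]\longrightarrow0 .
\end{equation}
Let $\omega$ be a cocycle with values in $I_{a,b}\otimes V_m$ which represents $y\otimes f$. The coefficient of $s^0$ in $\Eis(\omega,s)$ lifts it to $\mathcal E$. We have
\[
d\Eis(\omega,s)=s\Eis(dh_1\wedge\omega,s),
\]
so the differential of this lift is $\Res(dh_1\wedge\omega)$. By Lemma \ref{L:residue} and Proposition \ref{P:arch}(1), the connecting homomorphism of (\ref{E:ext}) is $\pm\delta$.

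Next we describe it topologically. Put $W_{a,b}=H^\bullet(\Phi_{a,b}R\Gamma(\mathcal S_{nm},V_m))[\e]_\Pi$. The inclusion $\Phi_{a,b}\subset\Phi$ induces a map $\iota:W_{a,b}\to W_m^\e$ which commutes with $\Aut(\C)$. By Lemma \ref{L:trunc}, $\Phi(\mathcal E)$ is the two-term complex $\mathcal E\to I_{a,b}[h_1,h_2]$, and $\Phi_{a,b}(\mathcal E)$ is its second term. So the inclusion $\mathcal E\subset\mathcal A_m$ induces a map $\alpha$ from (\ref{E:source}) to $W_{a,b}$, and $\iota\circ\alpha=\pm\delta$. It remains to prove that $\alpha$ commutes with $\Aut(\C)$. We do so by constructing its inverse.

The space $\partial=P(F)\backslash\GL_{nm}(\A)/K_{nm}^\circ$ maps to $\mathcal S_{nm}$. It also fibres in nilmanifolds over its quotient $\mathcal B$ by $N_{a,b}(\A)$. The higher direct images of $V_m$ on $\mathcal B$ are the local systems $H^q(\n,V_m)$. The $\e$-part of their cochain complexes is induced from those of $\mathcal S_{na}\times\mathcal S_{nb}$, with signature $\e$ on both factors. These identifications are rational \cite[Ch.~4]{HR}.

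Apply the exact functor $\Phi_{a,b}$ to the Leray filtration of $R\Gamma(\partial,V_m)$. By (F1) and (F2) for the Levi subgroup, the $\Pi$-part of the resulting spectral sequence involves only the Kostant summands attached to subsets $T\subset\{1,\dots,m\}$. By (\ref{E:length}), the subset $T=\{b+1,\dots,m\}$ is the only one of maximal degree. So there is an edge map to the cohomology of this summand.

For a complex $Y$ of representations of the Levi subgroup, evaluation at the identity maps the Jacquet module of $\Ind Y$ at $w$ to $Y$. It therefore maps $\Phi_{a,b}(\Ind Y)$ to a shift of $\Ind\,(\Phi\boxtimes\Phi)(Y)$. Compose the pull-back to $\partial$, the edge map, this map and the K\"unneth isomorphism. The result is a map $\rho$ from $W_{a,b}$ to (\ref{E:source}), and each step commutes with $\Aut(\C)$.

On differential forms, the edge map takes the constant term along $P$ and projects to the Kostant summand. By the definition of (\ref{E:ext}), $\rho\circ\alpha$ is therefore the identity up to sign. By (F3) and Lemma \ref{L:trunc}, $W_{a,b}$ is abstractly isomorphic to the admissible module (\ref{E:source}). Comparing dimensions at each level, we conclude that $\alpha$ is bijective, with inverse $\pm\rho$.
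\end{proof}

\section{Proof of main results}\label{S:proof}

\subsection{Auxiliary lemmas}

We put
\[
X_1=x_{2,1}\cdots x_{d,1},\qquad X_j=x_{1,j}\cdots x_{d,j}\quad(j\geq2),\qquad p_m(\Pi,\e)=\prod_{i=0}^{m-1}p(\Pi,(-1)^i\e).
\]
Thus $X_j$ is the product of a basis of $\mathfrak X_j$, and $X_1$ spans the top degree of $\bA_1$.

\begin{lemma}\label{L:bottom}
The family $p_m(\Pi,\e)^{-1}\cdot1\in\bA_m$ is equivariant.
\end{lemma}

\begin{proof}
Map $W_m^\e$ to Betti cohomology and restrict to the boundary face of $P_{(1,\dots,1)}$. Both maps commute with $\Aut(\C)$, and the restriction is computed by the constant term. By Proposition \ref{P:arch}(3), the class $\beta_m^\e\otimes\varphi$ goes to $\beta_1^\e\otimes\cdots\otimes\beta_1^{(-1)^{m-1}\e}\otimes\varphi$. This class lies in the module induced from the cuspidal cohomology of $\GL_n^m$, and it is non-zero for $\varphi\neq0$. The assertion follows from the definition of the Betti--Whittaker periods.
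\end{proof}

The next lemma is due to Grobner--Harris--Lapid \cite[\S\,5]{GHL} and Balasubramanyam--Raghuram \cite{BR}. We recall the argument in our notation.

\begin{lemma}\label{L:one}
Let $p^{\rm top}(\Pi,\e)$ be such that $X_1/p^{\rm top}(\Pi,\e)\in\bA_1$ is equivariant. There is a constant $C_1(\Pi_\infty,\e)\in\C^\times$, depending only on $F$, $\e$ and $\Pi_\infty$, such that
\[
L^*(1)\sim C_1(\Pi_\infty,\e)\cdot p^{\rm top}(\Pi,\e)\cdot p(\Pi^\vee,-\e).
\]
\end{lemma}

\begin{proof}
The Hecke eigenvalues of $\Pi$ do not occur in the boundary cohomology of $\mathcal S_n/\R_+$. So the Poincar\'e pairing between the $\Pi$-part and the $\Pi^\vee$-part is defined, and it commutes with $\Aut(\C)$. By (\ref{E:standing}), the orientation character is the sign of the norm, so $\e$ is paired with $-\e$. By the Jacquet--Shalika formula for the Petersson product, the pairing of $X_1\beta_1^\e\otimes\varphi$ with $\beta_1^{-\e}\otimes\varphi^\vee$ is
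\[
C_1(\Pi_\infty,\e)^{-1}\cdot L^*(1)\cdot[\varphi,\varphi^\vee]_f .
\]
Here $[\ ,\ ]_f$ is the normalized mirabolic pairing of the finite Whittaker models, which commutes with $t_\sigma$ \cite[\S\,5.3]{GHL}. The first factor is a constant depending on $F$ times the archimedean pairing of the two classes. It is non-zero by Poincar\'e duality for relative Lie algebra cohomology.
\end{proof}

Let $B_m=\bigwedge(y_{i,j})$ be the dual of $A_m$, with the ordered monomials in the $y_{i,j}$ dual to those in the $x_{i,j}$. We have inclusions $B_1\subset B_2\subset\cdots$. The transpose of $\Delta$ is the multiplication $B_a\otimes B_b\to B_{a+b}$. The dual of $\bA_m$ is the subalgebra $\bB_m$ generated by the $y_{i,1}-y_{1,1}$ and the $y_{i,j}$ with $2\leq j\leq m$. Define an isomorphism
\[
D:\bA_m\longrightarrow\bB_m,\qquad\langle x,D(y)\rangle=\int x\,\xi\,y .
\]
Let $\tau_m^\e$ be the scalar multiple of $D\circ\sigma_m^\e\circ D^{-1}$ which fixes $1\in\bB_m$.

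\begin{lemma}\label{L:mult}
Assume $\Pi$ is $(a+b)$-regular. For homogeneous $y\in\bA_a$ and $y'\in\bA_b$ we have
\begin{equation}\label{E:Pontryagin}
D\Big(M_*\big((\xi\otimes1)(y\otimes y')\big)\Big)=\pm\kappa\cdot D(y)D(y').
\end{equation}
Consequently,
\begin{equation}\label{E:tau}
\tau_{a+b}^\e(zz')=\tau_a^{(-1)^b\e}(z)\cdot\tau_b^\e(z'),\qquad z\in\bB_a,\ z'\in\bB_b .
\end{equation}
\end{lemma}

\begin{proof}
We have $\Delta(\xi)\cdot(\xi\otimes1)=\pm\,\xi\otimes\xi$. By Proposition \ref{P:arch}(4), the value on $x$ of the left side of (\ref{E:Pontryagin}) is therefore
\[
\pm\kappa\int\Delta(x)\cdot(\xi y\otimes\xi y')=\pm\kappa\,\langle\Delta(x),D(y)\otimes D(y')\rangle .
\]
This proves (\ref{E:Pontryagin}). By Proposition \ref{P:product} and Lemma \ref{L:residue}(2), the two sides of (\ref{E:tau}) then agree up to a scalar independent of $z$ and $z'$. The signs cancel because $\sigma$ preserves degrees. Taking $z=z'=1$ shows that the scalar is $1$.
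\end{proof}

\subsection{Main results}

Let $\widetilde\sigma_m^\e$ be the scalar multiple of $\sigma_m^\e$ which fixes $1\in\bA_m$. For $\sigma\in\Aut(\C/\Q(\Pi))$, these maps define the $\Q(\Pi)$-structure on $\bA_m$ considered in the introduction. We regard $\bA_m$ as the coalgebra dual to $\bB_m$. Its space of primitive elements is $\bigoplus_j\mathfrak X_j$.

\begin{thm}\label{T:main 1}
Assume $\Pi$ is $2m$-regular, and let $\sigma\in\Aut(\C)$.
\begin{itemize}
\item[(1)] The map $\widetilde\sigma_m^\e$ respects the coproduct. In particular it preserves each $\mathfrak X_j$.
\item[(2)] For $j\leq m$, the maps $\widetilde\sigma_m^\e$, $\widetilde\sigma_m^{-\e}$ and $\widetilde\sigma_j^\e$ agree on $\mathfrak X_j$.
\item[(3)] If $v_1,\dots,v_r$ is a basis of $\mathfrak X_m$, then $\widetilde\sigma_m^\e(v_1\cdots v_r)=\widetilde\sigma_m^\e(v_1)\cdots\widetilde\sigma_m^\e(v_r)$.
\end{itemize}
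\end{thm}

\begin{proof}
Put $z=1$ or $z'=1$ in (\ref{E:tau}). We find that $\tau_{a+b}^\e$ restricts to $\tau_b^\e$ on $\bB_b$ and to $\tau_a^{(-1)^b\e}$ on $\bB_a$. The cases $(a,b)=(1,m)$ and $(m,1)$ give $\tau_m^\e=\tau_m^{-\e}$. Now let $z,z'\in\bB_m$. Their product again lies in $\bB_m$. So the case $(a,b)=(m,m)$ gives
\[
\tau_m^\e(zz')=\tau_{2m}^\e(zz')=\tau_m^\e(z)\,\tau_m^\e(z').
\]
Thus $\tau=\tau_m^\e$ is a $\sigma$-linear automorphism of the graded algebra $\bB_m$.

A check on monomials shows that $\langle D^{-1}z,z'\rangle$ is the coefficient of a fixed top class in $z'z$, up to a sign depending only on the degrees. Since $\tau$ is multiplicative, there is a constant $\lambda$ such that
\[
\langle D^{-1}\tau z,\tau z'\rangle=\lambda\cdot\sigma\langle D^{-1}z,z'\rangle\qquad\text{for all }z,z'.
\]
Now $D^{-1}\tau D$ is a multiple of $\widetilde\sigma_m^\e$, and both $\widetilde\sigma_m^\e$ and $\tau$ fix $1$. Hence
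\[
\langle\widetilde\sigma_m^\e x,\tau z\rangle=\sigma\langle x,z\rangle,\qquad x\in\bA_m,\ z\in\bB_m .
\]
So $\widetilde\sigma_m^\e$ is contragredient to an algebra automorphism, which proves (1). Statement (2) follows because $\tau_m^\e=\tau_m^{-\e}$ restricts to $\tau_j^\e$ on $\bB_j$.

For (3), filter $\bA_m$ by the length of monomials. This filtration is dual to the filtration of $\bB_m$ by powers of the augmentation ideal. So $\widetilde\sigma_m^\e$ preserves it, and it acts on the graded pieces by the exterior powers of its action on the primitive elements. The two sides of (3) therefore differ by a combination of monomials of length less than $r$ and degree $r(2m-1)$. There are no such monomials, since every generator has degree at most $2m-1$.
\end{proof}

\begin{definition}
Assume $\Pi$ is $2j$-regular. We define $K_{2j-1}(\Pi,\e)$ to be the space of linear forms on $\mathfrak X_j$ which take values in $\Q(\Pi)$ on its $\Q(\Pi)$-structure. We choose a basis $(\gamma_k)$ and transport it to the conjugates of $\Pi$ by the maps $\widetilde\sigma_j^\e$. We put
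\[
R_j(\Pi,\e)=\det\big(\gamma_k(x_{i,j})\big),
\]
where the index $i=1$ is omitted when $j=1$. By Theorem \ref{T:main 1}(2) we may use the same basis for $\e$ and $-\e$.
\end{definition}

\begin{thm}\label{T:main 2}
Let $j\geq2$ and assume $\Pi$ is $2j$-regular. There is a constant
\[
C_j(\Pi_\infty,\e)\in\pi^{nd(j-1)}\cdot C_1(\Pi_\infty,\e)\cdot\Qb^\times,
\]
depending only on $F$, $j$, $\e$ and $\Pi_\infty$, such that
\[
L(j,\Pi\times\Pi^\vee)\sim C_j(\Pi_\infty,\e)\cdot p(\Pi,\e)\cdot p(\Pi^\vee,-\e)\cdot R_j(\Pi,\e).
\]
Moreover, (\ref{E:ratio}) holds.
\end{thm}

\begin{proof}
The element $X_j/R_j(\Pi,\e)$ is the product of the basis of $\mathfrak X_j$ dual to $(\gamma_k)$. By Theorem \ref{T:main 1}(3) and Lemma \ref{L:bottom}, the family
\begin{equation}\label{E:first}
\frac{X_j}{p_j(\Pi,\e)\,R_j(\Pi,\e)}\in\bA_j
\end{equation}
is equivariant. The same argument with $j=1$ shows that we may take
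\begin{equation}\label{E:top}
p^{\rm top}(\Pi,\e')=p(\Pi,\e')\,R_1(\Pi,\e)\qquad\text{for }\e'\in\{\e,-\e\}.
\end{equation}

Now take $(a,b)=(1,j-1)$ and $\e'=(-1)^{j-1}\e$. The element $D(X_1)\in\bB_1$ is a non-zero rational number. The elements $D(1)\in\bB_{j-1}$ and $D(X_j)\in\bB_j$ are both non-zero rational multiples of the top class of $\bB_{j-1}$. So (\ref{E:Pontryagin}) gives
\[
M_*\big((\xi\otimes1)(X_1\otimes1)\big)=\kappa_jX_j\quad\text{in }\bA_j,\qquad\kappa_j\in\kappa_{1,j-1}(\Pi_\infty,\e)\cdot\Q^\times\subset\pi^{nd(j-1)}\cdot\Qb^\times .
\]
Apply Proposition \ref{P:product} to the tensor product of the equivariant families $X_1/p^{\rm top}(\Pi,\e')$ and $1/p_{j-1}(\Pi,\e)$. We have $p(\Pi,\e')\,p_{j-1}(\Pi,\e)=p_j(\Pi,\e)$. By Lemma \ref{L:residue} and (\ref{E:top}), the family
\[
\frac{L^*(1)}{L(j)}\cdot\frac{\kappa_jX_j}{p_j(\Pi,\e)\,R_1(\Pi,\e)}\in\bA_j
\]
is equivariant. Comparing it with (\ref{E:first}), we obtain
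\[
\frac{L(j)}{L^*(1)}\sim\kappa_j\cdot\frac{R_j(\Pi,\e)}{R_1(\Pi,\e)} .
\]
The ratio of the two sides lies in $\Q(\Pi)^\times$, which gives (\ref{E:ratio}). The main assertion follows from Lemma \ref{L:one} and (\ref{E:top}), with $C_j=\kappa_jC_1$.
\end{proof}

\section{Compatibility with Borel's theorem}\label{S:Borel}

Each index $i\in\{1,\dots,d\}$ belongs to an archimedean place $v$ of $F$, and we then write $i\mid v$. Let $z_{v,j}$ be the class of the form (\ref{E:Borel form}) on $\GL_N(F_v)$, for large $N$. It vanishes if $v$ is real and $j$ is even. For $j\geq2$, Borel \cite{Bor74} proved that the remaining $z_{v,j}$ form a basis of ${\rm Hom}(K_{2j-1}(\mathcal O_F),\C)$. This is the space of primitive classes of degree $2j-1$ in the cohomology of $\GL(F)$. For $j=1$ the $z_{v,1}$ give the Dirichlet regulator on the units.

\begin{prop}\label{P:K}
Assume $\Pi$ is $2m$-regular and $j\leq m$. Assume that $j=1$ or $2j-1<2d(m-1)$. There is a surjection
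\[
K_{2j-1}(\Pi,\e)\longrightarrow K_{2j-1}(\mathcal O_F)\otimes\Q(\Pi)
\]
under which each of these classes $z_{v,j}$ pulls back to $\frac{2}{[F_v:\R]}\sum_{i\mid v}x_{i,j}$. It is bijective if $n=1$. It is also bijective if $n=2$, $F$ is totally real and $j$ is odd.
\end{prop}

\begin{proof}
If $j=1$ we take $m=1$. Let $z$ be a combination of the $z_{v,j}$ with rational values on $K_{2j-1}(\mathcal O_F)$. It defines a rational class in $H^{2j-1}(\mathcal S_{nm},\C)$ which is invariant under $\GL_{nm}(\A_f)$. For $j\geq2$ this class is pulled back from $\GL(F)$, and for $j=1$ from the idele class group. Cup product with $z$ thus commutes with $\Aut(\C)$.

By Proposition \ref{P:arch}(1), cup product with $z_{v,j}$ multiplies $\beta_m^\e$ by the restriction of $z_{v,j}$ to $L_m$. This restriction is the element in the statement. By Corollary \ref{C:W}, the rational structure of $\bA_m$ in degrees $0$ and $2j-1$ is that of Betti cohomology. So we obtain an injection ${\rm Hom}(K_{2j-1}(\mathcal O_F),\C)\to\mathfrak X_j$ defined over $\Q(\Pi)$, and we take its transpose. The last two statements follow by comparing dimensions.
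\end{proof}

Suppose that $F$ is totally imaginary and $\Pi$ is the trivial character. Then every regularity condition holds, and $R_j(\Pi,\e)$ is the Borel regulator of $F$. By the class number formula, (\ref{E:ratio}) becomes $\zeta_F(j)\in\pi^{dj}R_j(\Pi,\e)\cdot\Qb^\times$. This is Borel's formula \cite{Bor77}, up to an algebraic factor. For $n=2$ we obtain the following.

\begin{corollary}\label{C:Hilbert}
Let $F$ be totally real of degree $d$, let $n=2$, and let $j\geq2$ be even. Assume that the minimal weights of $\Pi_\infty$ are all at least $2j+1$. Then
\[
L(j,\Pi,\Ad)\in\pi^{d(j-2)}\cdot R_j(\Pi,\e)\cdot L(1,\Pi,\Ad)\cdot\Qb^\times,
\]
where $L(s,\Pi,\Ad)=L(s,\Pi\times\Pi^\vee)/\zeta_F(s)$.
\end{corollary}

\begin{proof}
The condition on the weights says that $\Pi$ is $2j$-regular. By Proposition \ref{P:K}, $R_1(\Pi,\e)$ is the regulator of the units of $F$, up to $\Q(\Pi)^\times$. So it is an algebraic multiple of $\Res_{s=1}\zeta_F(s)$. By the Siegel--Klingen theorem, $\zeta_F(j)\in\pi^{dj}\cdot\Qb^\times$. The assertion now follows from (\ref{E:ratio}).
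\end{proof}

\end{document}
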